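\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,mdframed}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\col}{col}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\BQL}{\mathsf{BQL}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\Prod}{\textsc{Prod}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title{Guessing the Determinant of a Random Matrix\\ is as Hard as Simulating Quantum Logspace}
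\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum computer with $O(\log n)$ qubits can approximate the determinant of an $n\times n$ matrix for almost every input drawn from the standard random ensembles. The best known classical algorithms use space and depth $O(\log^2 n)$. Boix-Adser\`a, Eldar and Mehraban proposed the goal of reaching logarithmic depth on almost every Wigner matrix. We show that this would give logarithmic-depth circuits for all of quantum logspace ($\BQL$), and that far weaker algorithms would do so too. For a uniformly random $\pm1$ matrix it is $\BQL$-hard to guess the sign of the determinant with probability $1/2+n^{-c}$, where $c>0$ is an absolute constant. It is also $\BQL$-hard to estimate $\log|\Det|$ with any constant advantage over the estimate that ignores the input. Both results hold for independent Gaussian entries as well. For the Gaussian orthogonal ensemble it is $\BQL$-hard to achieve constant covariance with any bounded function of the determinant. The reductions are randomized and have logarithmic depth. They hide an arbitrary quantum circuit in the Lanczos basis of a matrix whose distribution is statistically close to the ensemble.
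\end{abstract}

\section{Introduction}

\subsection{Background}

\subsubsection{Determinants in the worst case}

The determinant has Boolean circuits of depth $O(\log^2 n)$ \cite{Csa76,Ber84}, which gives the same bound on its space complexity. Boix-Adser\`a, Eldar and Mehraban \cite{BEM19} did better for approximation. They handle Hermitian and Hurwitz stable matrices of condition number $\kappa$ in depth $\tilde O(\log n\cdot\log\kappa)$, and they recover the sign. They left two directions open. The first was to reach logarithmic depth for $\kappa=\poly(n)$, and thereby for almost every Wigner matrix. The second was to prove that the case $\kappa=\poly(n)$ is complete for $\BQL$.

Fefferman and Remscrim \cite{FR21} proved this completeness, building on work of Ta-Shma \cite{Ta13} and of Fefferman and Lin \cite{FL18} on matrix inversion. Thus a worst-case classical algorithm in space $o(\log^2n)$ would improve Watrous's simulation of $\BQL$ in space $O(\log^2n)$ \cite{Wat03}. No such improvement is known (see \cite{LTC26} for a recent account), although a proof of $\mathsf L=\mathsf{BPL}$ has now been announced \cite{Ope26}.

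\subsubsection{Determinants of random matrices}

The hard instances of \cite{FR21} are built from quantum circuits and have very special structure. They leave open whether a typical matrix is easy, even for an algorithm that only has to be slightly better than guessing.

There is a natural guess to compare with. If $A$ has independent $\pm1$ or standard Gaussian entries, then
\begin{equation}\label{eq:X}
X(A):=\frac{\ln|\Det A|-\frac12\ln (n-1)!}{\sqrt{\frac12\ln n}}
\end{equation}
converges in law to $N(0,1)$. This is Girko's logarithmic law, proved in \cite{NV14,BPZ15}. So $|\Det A|$ is known to within a factor $e^{O(\sqrt{\log n})}$ before $A$ is read.

The usual worst-case to average-case reductions do not apply to this setting. Polynomial interpolation \cite{Lip91} needs exact or exponentially accurate values. Multiplication by a random matrix works over finite fields (see, e.g., \cite{HL26}), but over the reals it does not produce independent entries. For the permanent, the corresponding question is the Permanent-of-Gaussians conjecture of Aaronson and Arkhipov \cite{AA13}, which has also been studied algorithmically \cite{EM18}. For Gaussian determinants there are lower bounds when the input is accessible only through matrix-vector queries \cite{Chi26}. These do not bound depth or space.

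\subsection{Main Results}

We show that beating the blind guess is as hard as the worst case.

\begin{theorem}[sketch]
Each of the following tasks is $\BQL$-hard under randomized reductions of logarithmic depth.
\begin{enumerate}
\item For independent $\pm1$ or Gaussian entries, guess $\sgn\Det A$ with probability $1/2+n^{-c}$.
\item For the same ensembles, estimate $X(A)$ to within a given constant, with a constant advantage in success probability over the estimate $0$.
\item For the Gaussian orthogonal ensemble (GOE), output a bit that has constant covariance with some bounded function of $\Det A$.
\item For symmetric $\pm1$ matrices, approximate $\Det A$ to relative error $n^{-3}$ on $90\%$ of the inputs.
\end{enumerate}
\end{theorem}

In all these ensembles quantum logspace finds $\Det A$ to relative error $1/\poly(n)$ with probability $1-1/\poly(n)$. This places the first direction of \cite{BEM19} exactly.

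\begin{corollary}[sketch]
The determinant of almost every Wigner matrix can be approximated by circuits of depth $O(\log n)$ if and only if every problem in $\BQL$ has such circuits. Unless $\BQL$ can be simulated in space $o(\log^2n)$ with polynomial advice, none of the tasks above can be performed in space $o(\log^2n)$.
\end{corollary}

\noindent The formal statements are in Section \ref{sec:main}.

\subsection{Proof Overview}

We start from a product $V=U_\ell\cdots U_1$ of orthogonal $\ell\times\ell$ matrices and take $n$ to be a large power of $\ell$. The proof has three parts.

\paragraph{Hiding the circuit.} In its block Lanczos basis $Q_0,Q_1,\dots$, a normalized Gaussian matrix $H$ looks like a path: $HQ_t\approx Q_{t+1}+Q_{t-1}$ \cite{Tro84,DE02}. Rotating each block $Q_t$ turns this path into the clock Hamiltonian \cite{KSV02} of any circuit we like. We sample the rotated blocks first and then build $H$ around them. As in Kilian's randomization \cite{Kil88}, this uses the gates $U_t$ one at a time and never their products.

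For $\pm1$ entries we impose the path by flipping a small fraction of the entries of a uniform matrix, with suitable biases. We prove that the result is still almost uniform in total variation. The relative entropy comes down to third and fourth cumulants, whose leading terms combine into a Hermite polynomial of mean zero.

\paragraph{Reading the output.} If $Hv\approx0$ then $Q_{t+1}^Tv\approx-Q_{t-1}^Tv$. In the rotated basis, the blocks of $v$ therefore record the history of the computation. We show that it suffices for $v$ to have a small overlap with such a vector.

\paragraph{From determinants to near-null vectors.} The determinant is most sensitive in directions that the matrix almost annihilates. Any function correlated with it must share some of this sensitivity, which we extract by sampling. For the sign we use the gradient of a smoothed oracle, an idea from learning with queries \cite{DKKTZ24}. For the magnitude we use Girko's row-by-row expansion \cite{NV14,BPZ15}. For the GOE we use the identity $A\adj A=(\Det A)I$.

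\begin{mdframed}
\begin{enumerate}
\item Input: $U_1,\dots,U_\ell$. Sample random orthonormal blocks $F_0,\dots,F_s$.
\item Sample a matrix $A$ that couples $F_{t-1}$ to $F_t$ through $U_t$.
\item Call the determinant oracle on random modifications of $A$ and form a vector $v$.
\item Correlate $v^TF_0$ with a fixed combination of the $v^TF_t$, $t\ge\ell$.
\item Repeat in parallel and return the sign of the average.
\end{enumerate}
\end{mdframed}

\subsection{Discussion and Future Work}

Our lower bounds are conditional, and we do not decide whether $\BQL$ can be dequantized. The reductions read their random bits many times, so a logspace algorithm for one of our tasks gives $\BQL\subseteq\mathsf L/\poly$. We do not know whether it gives $\BQL=\mathsf L$. Our result for symmetric $\pm1$ matrices is weaker than for the other ensembles, and we expect the sign to be hard there too. It is also open whether the advantage $n^{-c}$ can be replaced by every inverse polynomial.

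\section{Preliminaries}

\subsection{Basics}

We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_F$ for the Frobenius norm. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $n^{-\omega(1)}$.

We use four ensembles of real $n\times n$ matrices. In the two \emph{independent ensembles} the entries are independent uniform signs, or independent standard Gaussians. The two \emph{Wigner ensembles} are the uniform symmetric sign matrices and the GOE, with variance $1$ off the diagonal and $2$ on it. Algorithms receive Gaussian entries clipped to $[-n,n]$ and rounded to $O(\log n)$ bits, and $\Det A$ refers to the unrounded matrix.

Besides the Berry--Esseen, Khintchine and Hanson--Wright inequalities, we use the following facts.
\begin{enumerate}
\item[(F1)] In all four ensembles, $\|A\|\le(2+n^{-1/4})\sqrt n$ w.o.p. This follows from the edge asymptotics of \cite{Sos99,FS10} and concentration of the norm about its median.
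\item[(F2)] In the Wigner ensembles, for $n^{-1/2}\le\theta\le1$, w.o.p.\ at least $\theta n/2$ eigenvalues of $A/\sqrt n$ lie in $[-\theta,\theta]$ \cite{EYY12}.
\item[(F3)] In all four ensembles, the least singular value is at most $t/\sqrt n$ with probability $O(t^{1/9}+e^{-n^{\Omega(1)}})$ \cite{RV08,Ver14}.
\item[(F4)] For the GOE, define $X(A):=(\ln|\Det A|-\frac12\ln n!+\frac14\ln n)/\sqrt{\ln n}$ in place of \eqref{eq:X}. Then $X(A)$ converges in law to $N(0,1)$ \cite{TV12}.
\end{enumerate}

On Gaussian space or on the cube, let $T_r$ be the noise operator. Thus $T_rf(x)=\E[f(x')\mid x]$ for an $r$-correlated copy $x'$ of $x$, and $T_r$ multiplies the degree-$j$ Hermite or Fourier component by $r^j$. On the cube, $\nabla$ is the gradient of the multilinear extension. In both cases, for $|f|\le1$,
\begin{equation}\label{eq:grad}
\nabla T_rf(x)=\frac r{1-r^2}\,\E[f(x')(x'-rx)\mid x],\qquad \|\nabla T_rf(x)\|\le\frac r{\sqrt{1-r^2}}.
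\end{equation}
The bound is Bessel's inequality. If $1-r\ge1/\poly(n)$, then polynomially many parallel calls to $f$ estimate this gradient to any inverse polynomial accuracy, w.o.p.

\subsection{Quantum logspace and reductions}

We treat $\BQL$ as a class of promise problems. An instance of $\Prod$ consists of orthogonal $\ell\times\ell$ matrices $U_1,\dots,U_\ell$ with entries in $\{0,\pm1,\pm1/\sqrt2\}$. The product $V=U_\ell\cdots U_1$ is promised to satisfy $|V_{11}|\ge1/3$, and the goal is to find $\sgn V_{11}$.

Every problem in $\BQL$ reduces to $\Prod$ in logarithmic space. Indeed, by \cite{FR21} it is decided by a logspace-uniform unitary circuit $C$ on logarithmically many qubits, with Hadamard, CNOT and $T$ gates. We have $\langle0|C^\dagger Z_1C|0\rangle=1-2\Pr[\text{accept}]$. It remains to replace complex entries by real $2\times2$ blocks and to pad with identities.

\begin{definition}[Hardness]
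A \emph{shallow reduction} is a logspace-uniform family of Boolean circuits of polynomial size, logarithmic depth and fan-in $2$, with random input bits and one layer of oracle gates. A task is \emph{$\BQL$-hard} if a shallow reduction decides $\Prod$ with error at most $1/3$ from any oracle that performs the task for all large $n$.
\end{definition}

An oracle may be randomized, with fresh coins in each call. We describe reductions in real arithmetic and treat precision in Appendix \ref{app:bool}. All of them pass through the following task.

\begin{definition}[Finders]
Let
\[
\omega_\eta(A,v)=\max\{\langle u,v\rangle^2:\ \|u\|=1,\ \|Au\|\le\eta\sqrt n\},
\]
with value $0$ if there is no such $u$. An \emph{$(\varepsilon,\delta)$-finder} for an ensemble is a randomized map $A\mapsto v$ with $\|v\|\le1$ and $\E\,\omega_{n^{-\varepsilon}}(A,v)\ge\delta$.
\end{definition}

\section{Hiding a Circuit in a Random Matrix}\label{sec:plant}

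\subsection{Coordinates and parameters}

For the Wigner ensembles let $\cS$ be the space of symmetric $n\times n$ matrices, and let $W_t=\R^n$ for all $t$. For the independent ensembles let $\cS$ consist of the matrices $\left(\begin{smallmatrix}0&A^T\\A&0\end{smallmatrix}\right)$, and let $W_t$ be the first half of $\R^{2n}$ for even $t$ and the second half for odd $t$. In both cases the elements of $\cS$ map $W_{t-1}$ into $W_t$, and we identify $\R^n$ with $W_0$.

Give $\cS$ the inner product $\langle B,B'\rangle=\frac12\tr(BB')$. It has an orthonormal basis $(S_e)$ of $N\le n^2$ matrices of the form $E_{ij}+E_{ji}$ or $\sqrt2E_{ii}$. Subscripts $e,f$ denote coordinates in this basis. Let $\mu$ be the law on $\cS$ with independent coordinates, Gaussian or $\pm1$ according to the ensemble.

A sample $B\sim\mu$ determines a sample $A$ of the ensemble. It is the lower left block of $B$ in the independent case and $B$ itself in the Wigner case, except that for symmetric signs we divide the diagonal by $\sqrt2$. Put $H=B/\sqrt n$. Then $\|H\|\le2+2n^{-1/4}$ w.o.p., and $\|Bu\|\le\|Au\|+\|u\|$ for $u\in W_0$.

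Fix a large integer constant $m$ and set
\[
n=\ell^m,\qquad K=\ell^3,\qquad s=8K,\qquad \sigma=\ell^{-20},\qquad\rho=\sqrt{1-\sigma^2}.
\]
We write $Y\prec n^{-\alpha}$ if $(\E|Y|^q)^{1/q}=O(\ell^Cn^{-\alpha})$ for every fixed $q$, where $C$ is an absolute constant, independent of $q$ and $m$. This relation respects products and conditional expectations. It also respects maxima over $\poly(n)$ indices, as one sees by taking $q$ large.

\subsection{The Lanczos process with noise}

Let $Z_0,\dots,Z_s$ be independent, where $Z_t$ has $\ell$ independent standard Gaussian columns in $W_t$. Given $B$, set $Y_0=Z_0$ and
\begin{equation}\label{eq:lanczos}
Y_t=\Pi_t(\rho BQ_{t-1}+\sigma Z_t)\quad(t\ge1),\qquad R_t=(Y_t^TY_t)^{1/2},\qquad Q_t=Y_tR_t^{-1}.
\end{equation}
Here $\Pi_t$ projects onto the part of $W_t$ orthogonal to the columns of $Q_0,\dots,Q_{t-1}$. The \emph{transcript} is $\tau=(Q_t,R_t)_{t\le s}$. The \emph{true law} is the law of $(B,\tau)$ when $B\sim\mu$.

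Let $\gamma$ be the law of $\tau$ when we use $Y_t=\Pi_tZ_t$ instead. By rotation invariance, $\gamma$ has the following description. The $Q_t$ together form a uniformly random orthonormal frame in $\R^n$, or, in the independent case, two independent uniform frames in $W_0$ and $W_1$. The $R_t$ are independent of each other and of the frames, and $R_t^2$ is a Wishart matrix with $\operatorname{rank}\Pi_t$ degrees of freedom.

A transcript defines a matrix $y\in\cS$ and a linear map $P$ on $\cS$:
\begin{equation}\label{eq:yP}
y=\sum_{t=1}^s\big(Q_tR_tQ_{t-1}^T+\text{transpose}\big),\qquad
PB=\sum_{t=1}^s\big(\Pi_tBQ_{t-1}Q_{t-1}^T+\text{transpose}\big).
\end{equation}
The map $(Y'_t)_t\mapsto\sum_t(Y'_tQ_{t-1}^T+\text{transpose})$ is an isometry from tuples with $Y_t'=\Pi_tY_t'$, in the Frobenius norm, onto a subspace $\cV\subseteq\cS$. It sends $(Y_t)_t$ to $y$, and $P$ is the orthogonal projection onto $\cV$.

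Multiplying the Gaussian densities of the steps in \eqref{eq:lanczos}, we find that the density of $\tau$ given $B$, relative to $\gamma$, is
\begin{equation}\label{eq:mehler}
\cM(y,B)=\sigma^{-\dim\cV}\exp\left(\frac{2\rho\langle y,PB\rangle-\rho^2\|y\|^2-\rho^2\|PB\|^2}{2\sigma^2}\right),
\end{equation}
with norms taken in $\cS$. For Gaussian matrices, this kind of conditioning on adaptive matrix-vector products is familiar from \cite{Bol14,BHSW20}.

\subsection{Sampling the transcript first}

\begin{mdframed}
\begin{algorithm}[The planted law]\label{alg:plant}\ 
\begin{enumerate}
\item Draw $\tau\sim\gamma$ and an independent $G\sim\mu$. Form $y$ and $P$.
\item \textbf{Gaussian entries:} output $B=G-(1-\sigma)PG+\rho y$.
\item \textbf{Sign entries:} let $a=y-PG$ and $w=\rho\sigma^{-2}a$. Choose the $B_e\in\{\pm1\}$ independently, with $\Pr[B_e=\beta]$ proportional to $(1+\rho G_e\beta)\exp(w_e\beta)$.
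\end{enumerate}
\end{algorithm}
\end{mdframed}

We first record some sizes under the planted law. The entries of $Q_t$ are $\prec n^{-1/2}$, and $\|R_t-\sqrt nI\|\prec1$. Also $P_{ef}=\sum_t\tr(S_e\Pi_tS_fQ_{t-1}Q_{t-1}^T)$. Together with Khintchine's inequality this gives
\begin{equation}\label{eq:flat}
P_{ef}\prec n^{-1},\qquad \sum_fP_{ef}^2=P_{ee}\prec n^{-1},\qquad y_e,\ a_e,\ w_e\prec n^{-1/2}.
\end{equation}

Let $\psi(\beta,w)=\ln(\cosh w+\rho\beta\sinh w)$ be the cumulant generating function of a sign with mean $\rho\beta$. Each of its derivatives in $w$ is bounded by an absolute constant. For $\beta=\pm1$, write $\psi(\beta,w)=\rho\beta w+\frac12\sigma^2w^2+\Delta(\beta,w)$. Then
\begin{equation}\label{eq:Delta}
\Delta(\beta,w)=-\tfrac13\rho\sigma^2\beta w^3+\tfrac1{12}\sigma^2(3\rho^2-1)w^4+O(|w|^5).
\end{equation}
In the sign case $\E[B_e\mid\tau,G]=\psi'(G_e,w_e)$, so
\begin{equation}\label{eq:decomp}
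B=\rho G+\rho a+\eta+\xi,\qquad \eta_e=-\rho\sigma^2G_ew_e^2+O(|w_e|^3)\prec n^{-1}.
\end{equation}
Given $(\tau,G)$, the vector $\eta$ is fixed and the $\xi_e$ are independent, centered and bounded by $2$.

\begin{lemma}[Planting is undetectable]\label{lem:tv}
The planted and true laws of $(B,\tau)$ are equal for Gaussian entries. For sign entries their total variation distance is $\prec n^{-1/8}$.
\end{lemma}

\begin{proof}
The true law is $\mu(dB)\gamma(d\tau)\cM(y,B)$. In the Gaussian case, completing the square shows that $\cM(y,B)\mu(dB)$ is the Gaussian measure with mean $\rho y$ and covariance $I-\rho^2P$. This is what Algorithm \ref{alg:plant} samples.

For signs we extend both laws to quadruples $(\tau,G,B,y')$ with $y'\in\cV$, and put $w'=\rho\sigma^{-2}(y'-PB)$. In the planted law let $y'=\rho PG+\sigma z$, where $z$ is a fresh standard Gaussian vector in $\cV$. In the true law let $y'$ be a fresh standard Gaussian vector in $\cV$, and draw $G$ from $(B,w')$ by the rule that draws $B$ from $(G,w)$.

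Take the reference measure in which $\tau\sim\gamma$, $y'$ is standard Gaussian in $\cV$, and $(G,B)$ is an independent $\rho$-correlated pair of uniform sign vectors. Relative to it, the planted and true laws have densities
\[
\cM(y',G)\exp\Big(\langle w,B\rangle-\sum_e\psi(G_e,w_e)\Big)
\quad\text{and}\quad
\cM(y,B)\exp\Big(\langle w',G\rangle-\sum_e\psi(B_e,w'_e)\Big).
\]
Substituting $\sigma^2w=\rho(y-PG)$ gives
\begin{multline*}
\sigma^2\Big(\ln\cM(y',G)+\dim\cV\cdot\ln\sigma+\langle w,B-\rho G\rangle-\tfrac12\sigma^2\|w\|^2\Big)\\
=\rho\langle y,B\rangle+\rho\langle y',G\rangle-\rho\langle PG,PB\rangle-\tfrac12\rho^2(\|y\|^2+\|y'\|^2).
\end{multline*}
The right side is symmetric under $(G,y)\leftrightarrow(B,y')$. So only the terms $\Delta$ survive in the ratio of the densities, and the relative entropy of the planted law with respect to the true law is
\begin{equation}\label{eq:KL}
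\sum_e\E\big[\Delta(B_e,w'_e)-\Delta(G_e,w_e)\big],
\end{equation}
with the expectation under the planted law. By Lemma \ref{lem:cumulant} in Appendix \ref{app:tech}, up to an error $\prec n^{-1/4}$ this equals
\[
\frac1{12}\sum_e\E_\gamma\big[\rho^4(y_e^4-6y_e^2P_{ee}+3P_{ee}^2)\big].
\]

This expression involves only $\gamma$, so we may evaluate it in the Gaussian model. There $B_e$ given $\tau$ has law $N(\rho y_e,1-\rho^2P_{ee})$, and the bracket is exactly $\E[B_e^4-6B_e^2+3\mid\tau]$. Its mean is zero because $B_e$ is standard Gaussian. Pinsker's inequality completes the proof.
\end{proof}

\begin{lemma}[The matrix acts as a path]\label{lem:path}
If $m$ is large enough, then under the true law, with probability $1-O(\ell^{-4})$,
\[
\|R_t/\sqrt n-I\|\le\sigma\quad(0\le t\le s),\qquad
\|Q_j^THQ_{t-1}-\delta_{j,t-2}I\|\le\sigma\quad(0\le j<t\le s).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:tv} we may use the planted law. There $B-\rho y$ equals $G-(1-\sigma)PG$ or $\rho(G-PG)+\eta+\xi$. Since $\|\eta\|\prec1$, its inner product with any unit vector of $\cS$ determined by $\tau$ is $\prec1$. Hence $\|Q_j^T(B-\rho y)Q_{t-1}\|\prec1$. For $j<t$, the matrix $Q_j^TyQ_{t-1}$ is $R_{t-1}$ if $j=t-2$ and zero otherwise. Now use $\|R_t-\sqrt nI\|\prec1$, the bound $1-\rho\le\sigma^2$, and Markov's inequality.
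\end{proof}

\subsection{Inserting the gates}

Put $U_t=I$ for $t>\ell$, and let $V_t=U_t\cdots U_1$ with $V_0=I$.

\begin{lemma}\label{lem:gauge}
Draw $(F_t,\hat R_t)_{t\le s}\sim\gamma$. Run Algorithm \ref{alg:plant} with $P$ formed from the blocks $F_t$ and with
\[
y=\sum_{t=1}^s\big(F_tU_t\hat R_tF_{t-1}^T+\text{\rm transpose}\big).
\]
Then there is a transcript $\tau=(Q_t,R_t)_t$ with $F_t=Q_tV_t^T$ such that $(B,\tau)$ has the planted law.
\end{lemma}

\begin{proof}
Let $Q_t=F_tV_t$, $R_0=\hat R_0$ and $R_t=V_{t-1}^T\hat R_tV_{t-1}$. Uniform frames are invariant under these rotations and Wishart matrices are invariant under conjugation, so $\tau\sim\gamma$. The map $P$ depends only on the column spaces of the blocks. Finally, $Q_tR_tQ_{t-1}^T=F_tV_tV_{t-1}^T\hat R_tF_{t-1}^T=F_tU_t\hat R_tF_{t-1}^T$.
\end{proof}

The products $V_t$ appear only in the analysis. The sampler never computes them.

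\section{Reading the Output from a Near-Null Vector}

\begin{theorem}\label{thm:finder}
For every $\varepsilon>0$ there is $c>0$ such that, for each of the four ensembles, implementing an $(\varepsilon,n^{-c})$-finder is $\BQL$-hard.
\end{theorem}

Take $m\ge8/\varepsilon$ so large that Lemma \ref{lem:path} holds and the distance in Lemma \ref{lem:tv} is $O(\ell^{-4})$. Let $c=1/m$. Let $v\in W_0$ be the finder's output on $A$.

We use the Chebyshev polynomials $\chi_j$ and $p_j$ defined by
\[
\chi_j(2\cos\theta)=\cos j\theta,\qquad p_{-1}=0,\quad p_0=1,\quad p_j(x)=xp_{j-1}(x)-p_{j-2}(x).
\]
They satisfy $|p_j|\le j+1$ on $[-2,2]$, and $\chi_j=(p_j-p_{j-2})/2$ for $j\ge2$. Let $\mathcal N$ be the event $\|H\|\le2+2n^{-1/4}$. For large $m$ we have $|\chi_j(x)|\le2$ whenever $j\le s$ and $|x|\le2+2n^{-1/4}$.

\subsection{Error propagation}

The overlaps $v^TQ_t$ have size about $n^{-1/2}$, far below the error $\sigma$ of a single step. We therefore need to know that the errors are not aligned with $v$.

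\begin{lemma}\label{lem:duhamel}
Under the true law, with probability $1-O(\ell^{-4})$, the event $\mathcal N$ holds and for all $j,t\le s$,
\[
\|v^T\chi_j(H)Z_t\|\le2\ell,\qquad \big\|\sqrt n\,v^TQ_t-v^Tp_t(H)Z_0\big\|=O(\ell^{-4}).
\]
\end{lemma}

\begin{proof}
The $Z_t$ are independent of $(B,v)$. So on $\mathcal N$ the vector $v^T\chi_j(H)Z_t$ has $\ell$ conditionally independent Gaussian entries of variance at most $4$. This gives the first bound. Assume it, along with Lemma \ref{lem:path} and $\|Z_t\|\le2\sqrt n$.

Expand $\Pi_t$ in \eqref{eq:lanczos} and divide by $\rho\sqrt n$. With $Q_{-1}=0$, we get
\[
Q_t=HQ_{t-1}-Q_{t-2}+D_t,\qquad D_t=\sum_{j\le t}Q_jC_{jt}+\frac{\sigma Z_t}{\rho\sqrt n},\qquad\|C_{jt}\|=O(\sigma).
\]
Therefore $Q_t=p_t(H)Q_0+\sum_{j=1}^tp_{t-j}(H)D_j$.

For a matrix $Y$ with $\ell$ columns define the seminorm
\[
|Y|_k=\sqrt n\,\max\{\|v^Tp(H)Y\|:\ \deg p\le k,\ |p|\le1\text{ on }[-2,2]\}.
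\]
Such a polynomial $p$ has coefficients of size at most $2$ in the basis $\chi_j$. Hence $|Z_t/\sqrt n|_s=O(\ell^4)$ and $|Q_0|_s=O(\ell^4)$. Also $|p_j(H)Y|_k\le(j+1)|Y|_{k+j}$.

Let $\Gamma=\max_t|Q_t|_{s-t}$, which is finite. Then $|D_j|_{s-j}=O(\sigma(s\Gamma+\ell^4))$, and so
\[
|Q_t-p_t(H)Q_0|_{s-t}=O\big(\sigma s^2(s\Gamma+\ell^4)\big).
\]
This gives $\Gamma\le O(\ell^7)+O(\sigma\ell^9)\Gamma$, whence $\Gamma=O(\ell^7)$. The last display is then $O(\sigma\ell^{16})=O(\ell^{-4})$. Replacing $\sqrt nQ_0$ by $Z_0$ costs a further $O(\sigma\ell^7)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:finder}}

We need a polynomial that is close to $1$ near zero, is almost nonnegative, and involves only times $t\ge\ell$. Let $g=\frac1K\sum_{j=1}^K\chi_{4j}$, so that $g(0)=1$. From $\chi_i\chi_j=(\chi_{i+j}+\chi_{|i-j|})/2$ we get $g^2=\sum_{i\le s}c_i\chi_i$ with $0\le c_i\le2/K$ and $\sum_i c_i=1$. Define
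\[
q=\sum_{i=\ell+2}^sc_i\chi_i=\sum_{t=\ell}^sd_tp_t,\qquad\text{so that}\quad\sum_t|d_t|\le1.
\]
On $\mathcal N$ we have $\|q(H)\|\le2$ and $\|q(H)-g(H)^2\|=O(\ell^{-2})$.

Let $u$ attain the maximum in $\omega=\omega_{n^{-\varepsilon}}(A,v)$. Then $\|Hu\|\le2\ell^{-8}$. Markov's inequality for polynomials gives $|g(x)-1|=O(K^2|x|)$ on the spectrum of $H$, so $\|g(H)u-u\|=O(\ell^{-2})$. Since $v^Tg(H)^2v\ge\langle g(H)u,v\rangle^2$, we obtain $v^Tq(H)v\ge\omega-O(\ell^{-2})$ on $\mathcal N$. This also holds if no $u$ exists. As $\E\omega\ge1/\ell$,
\[
\vartheta:=\E[1_{\mathcal N}\,v^Tq(H)v]\ge\frac1{2\ell}.
\]

The reduction samples $B$ as in Lemma \ref{lem:gauge}, calls the finder, and computes
\[
S=n\,(v^TF_0e_1)\sum_{t=\ell}^sd_t\,v^TF_te_1 .
\]
Let $\bar S$ be $S$ clipped to $[-\ell^2,\ell^2]$. Here $F_0=Q_0$, and $F_t=Q_tV^T$ for $t\ge\ell$. So $\bar S$ is a bounded function of $(\tau,v)$, and passing to the true law changes its mean by $O(\ell^{-2})$.

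Under the true law put
\[
S^*=1_{\mathcal N}\,(v^TZ_0e_1)\,(v^Tq(H)Z_0V^Te_1).
\]
Lemma \ref{lem:duhamel} gives $|S-S^*|=O(\ell^{-3})$ with probability $1-O(\ell^{-4})$. Since $Z_0$ is independent of $(B,v)$, we have $\E S^*=\vartheta V_{11}$ and $\E(S^*)^2\le12$. In particular, clipping $S^*$ changes its mean by at most $12\ell^{-2}$. Altogether,
\[
\E\bar S=\vartheta V_{11}+O(\ell^{-2}),\qquad|\vartheta V_{11}|\ge\frac1{6\ell}.
\]
By Chebyshev's inequality, the average of $\ell^7$ independent copies of $\bar S$ has the sign of $V_{11}$ with probability $1-o(1)$. \qed

\section{From Determinants to Near-Null Vectors}

Each lemma in this section builds a finder from an oracle by a shallow reduction. A randomized oracle with values in $[-1,1]$ is identified with its mean.

For a matrix $M\ne0$, let $\col(M)$ be a column chosen with probability proportional to its squared norm and then normalized. Put $\col(0)=0$. For every matrix $\Pi$ and $M\neq0$,
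\begin{equation}\label{eq:col}
\E\|\Pi\col(M)\|^2=\|\Pi M\|_F^2/\|M\|_F^2.
\end{equation}

For the independent ensembles we count rows from the bottom. Let $x_k$ be row $n-k+1$, and let $\cF_k$ be generated by the $n-k$ rows above it. Let $J_k$ be the projection onto a $k$-dimensional subspace of the kernel of those $n-k$ rows, chosen as a function of them. Lemma \ref{lem:deloc} in Appendix \ref{app:tech} shows that w.o.p.
\begin{equation}\label{eq:deloc}
\max_j\,(J_k)_{jj}\le6k/n+4n^{-1/8}.
\end{equation}

\subsection{The sign}

\begin{lemma}\label{lem:sign}
In an independent ensemble, suppose $|f|\le1$ and $\E[f(A)\sgn\Det A]\ge\alpha\ge n^{-1/100}$. Then $f$ yields a $(1/4,\Omega(\alpha^8))$-finder.
\end{lemma}

\begin{proof}
Fix the first $n-1$ rows, write $J_1=\nu\nu^T$, and view $f$ as a function of the last row $x$. The determinant is a fixed multiple of $\langle\nu,x\rangle$, so $\E|\E_x[f\sgn\langle\nu,x\rangle]|\ge\alpha$. By \eqref{eq:deloc} we may assume $\|\nu\|_\infty\le3n^{-1/16}$.

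Let $h(x)=\tanh(\langle\nu,x\rangle/\beta)$, where $\beta$ is a small constant times $\alpha$. By Berry--Esseen,
\[
\E_x|h-\sgn\langle\nu,x\rangle|=O(\beta+\|\nu\|_\infty)\le\alpha/4.
\]
Let $r=1-\alpha^2\beta^2/16$. Then $\E_x(h-T_rh)^2\le(1-r)\E_x\|\nabla h\|^2\le\alpha^2/16$. Since $T_r$ is self-adjoint, it follows that $\E|\E_x[h\,T_rf]|\ge\alpha/3$.

The function $h$ is odd and so has mean zero. Comparing components of each degree gives
\[
\E_x[h\,T_rf]=\int_0^1\E_x\langle\nabla T_rf,\ T_u\nabla h\rangle\,du.
\]
By Taylor's theorem, $\nabla h(x)$ is a multiple of $\nu$ of length at most $1/\beta$, plus a vector of length $O(\|\nu\|_\infty/\beta^2)$. Averaging preserves this form, so it holds for $T_u\nabla h$ too.

The finder draws a fresh row $x$ and outputs an estimate of $v=\sqrt{1-r^2}\,\nabla T_rf(x)$. By \eqref{eq:grad}, $\|v\|\le1$. The identity above gives
\[
\frac\alpha3\cdot\frac{\alpha\beta}4\le\frac{\E|\langle v,\nu\rangle|}\beta+O(n^{-1/16}\beta^{-2}).
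\]
As $n^{-1/16}=o(\alpha^5)$, we get $\E\langle v,\nu\rangle^2=\Omega(\alpha^8)$. The actual last row of $A$ is independent of $(v,\nu)$, so $\|A\nu\|\le2$ with conditional probability at least $3/4$.
\end{proof}

\subsection{The magnitude}

\begin{lemma}\label{lem:mag}
For every $\alpha>0$ there is $\varepsilon>0$ with the following property. In an independent ensemble, suppose $|f|\le1$ and $|\Cov(f(A),1_{X(A)\le\theta_n})|\ge\alpha$ for some thresholds $\theta_n$. Then $f$ yields an $(\varepsilon/4,\Omega(1))$-finder.
\end{lemma}

\begin{proof}
Let $L=\ln n$ and $\zeta_k=(x_k^TJ_kx_k-k)/(k\sqrt{2L})$. These are martingale differences as $k$ decreases. Lemma \ref{lem:girko} in Appendix \ref{app:tech} shows that $X-\sum_{k\le n}\zeta_k\to0$ in probability, and that
\begin{equation}\label{eq:zeta}
\E|\zeta_k|^q=O((kL)^{-q/2}),\qquad\sum_k\E\Big|\E[\zeta_k^2\mid\cF_k]-\frac1{kL}\Big|=O(1/L).
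\end{equation}

\emph{Splitting the covariance among the rows.} Let $k_1=\lfloor n^{1-\varepsilon}\rfloor$ and $X_k=\sum_{k<j\le k_1}\zeta_j$. Let $f_k=\E[f\mid\cF_k]$ and $\delta_k=f_{k-1}-f_k$, so that $\sum_k\E\delta_k^2\le1$. For a bounded function $\varphi$ with three bounded derivatives, let $\varphi_k$ be its convolution with a centered Gaussian of variance $\sum_{j\le k}1/(jL)$. Telescoping gives
\[
\E[f\varphi(X_0)]-\varphi_{k_1}(0)\,\E f
=\sum_{k\le k_1}\E[\delta_k\varphi_{k-1}(X_k+\zeta_k)]+\sum_{k\le k_1}\E\big[f_k\big(\varphi_{k-1}(X_k+\zeta_k)-\varphi_k(X_k)\big)\big].
\]
The second sum is $o(1)$, by a second-order Taylor expansion and \eqref{eq:zeta}. In the first sum we expand to first order. The constant terms vanish, and the remainders add up to $O(\sum_k\E|\delta_k|\zeta_k^2)=O(1/L)$ by Cauchy--Schwarz. The case $f=1$ shows that $\E\varphi(X_0)=\varphi_{k_1}(0)+o(1)$. Hence
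\begin{equation}\label{eq:cov}
|\Cov(f,\varphi(X_0))|\le\|\varphi'\|_\infty\sum_{k\le k_1}\E\big|\E[\delta_k\zeta_k\mid\cF_k]\big|+o(1),
\end{equation}
uniformly over translates of $\varphi$.

Let $\varphi$ be a smooth step of width $\alpha/10$ at $\theta_n$. Since $X$ is asymptotically standard normal, $\E|\varphi(X)-1_{X\le\theta_n}|\le\alpha/10$. The terms $\zeta_k$ with $k>k_1$ have total variance $\varepsilon+o(1)$. So $\E|\varphi(X)-\varphi(X_0)|\le\alpha/10$ if $\varepsilon$ is small in terms of $\alpha$. The left side of \eqref{eq:cov} is then at least $\alpha/2$, and the sum on the right is $\Omega(1)$.

\emph{Extracting a vector.} Let $M_k=\E[f\cdot(x_kx_k^T-I)\mid\cF_k]$. For symmetric $M$, the variance of $x_k^TMx_k$ is at most $2\|M\|_F^2$. Cauchy--Schwarz with $M=M_k$ therefore gives $\|M_k\|_F^2\le2\E[\delta_k^2\mid\cF_k]$. Moreover,
\[
|\E[\delta_k\zeta_k\mid\cF_k]|=\frac{|\tr(J_kM_k)|}{k\sqrt{2L}}\le\frac{\|J_kM_k\|_F}{\sqrt{kL}}.
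\]
Put $b_k=\|J_kM_k\|_F/(\|M_k\|_F+1/n)$. Then
\[
\Omega(1)\le\Big(\sum_{k\le k_1}\E(\|M_k\|_F+1/n)^2\Big)^{1/2}\Big(\sum_{k\le k_1}\frac{\E b_k^2}{kL}\Big)^{1/2},
\]
and the first factor is $O(1)$.

The finder picks $k\le k_1$ with probability proportional to $1/k$. It computes an estimate $\tilde M$ of $M_k$ with Frobenius error $n^{-2}$, using fresh completions of the first $n-k$ rows, and outputs $v=\col(\tilde M)$. By \eqref{eq:col}, $\E\|J_kv\|^2\ge\E b_k^2-O(1/n)=\Omega(1)$.

The unit vector $u$ along $J_kv$ is annihilated by the first $n-k$ rows of $A$ and is independent of the others. So $\|Au\|^2$ has conditional mean $k\le n^{1-\varepsilon}$, and $\|Au\|\le n^{-\varepsilon/4}\sqrt n$ with conditional probability $1-o(1)$.
\end{proof}

\subsection{Every function of a GOE determinant}

For the GOE we have $A=B$, a standard Gaussian vector in $\cS$. Let $h=\varphi(\Det B)$, where $\varphi$ is Borel and $|\varphi|\le1$. Let $h_j$ be its degree-$j$ Hermite component. We regard gradients as symmetric matrices and put $M_j=\nabla h_{j+1}=\sum_e(\partial_eh_{j+1})S_e$. For matrix-valued functions write $\|M\|_2^2=\E\|M\|_F^2$, so that $\|M_j\|_2^2=2(j+1)\E h_{j+1}^2$. Let $M^\circ$ denote the traceless part of $M$.

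Define the mutually adjoint operators
\[
\fa M=\sum_eS_e\,\partial_eM,\qquad\fa^*M=\sum_eS_e\,\partial_e^*M,\qquad\text{where }\partial_e^*=B_e-\partial_e.
\]
They lower and raise the Hermite degree by one, and $BM=\fa M+\fa^*M$.

\begin{lemma}[Low degrees carry little weight]\label{lem:fock}\ 
\begin{enumerate}
\item On functions of Hermite degree $j$, $\|\fa\fa^*-(n+1)\|\le2j$.
\item For all $j\ge0$, $(\fa^*M_{j-1}+\fa M_{j+1})^\circ=0$, where $M_{-1}=0$.
\item For $1\le i\le n^{1/4}$, $\E h_i^2=O(1/(i\ln n))$, uniformly in $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\sum_eS_e^2=(n+1)I$, we have $\fa\fa^*=(n+1)+\sum_{e,f}S_eS_f\partial_f^*\partial_e$. Identify a column of degree $j$ with an element of $\R^n\otimes\mathrm{Sym}^j\cS$. The last sum acts on it as a sum of $j$ copies of the map $u\otimes Y\mapsto\sum_fYS_fu\otimes S_f$ on $\R^n\otimes\cS$. This map sends the tensor $u_aY_{bc}$ to $Y_{ab}u_c+Y_{ac}u_b$. It is a sum of two permutations of the indices, so its norm is at most $2$.

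(2) If $\varphi$ is smooth with compact support, then $\nabla h=2\varphi'(\Det B)\adj B$. So $B\nabla h$ is a multiple of $I$, and the claim is the degree-$j$ part of this statement. The claim involves finitely many Hermite components, so it extends to all $\varphi$ by approximation in $L^2$.

(3) We have $\tr\fa^*M_j=2(j+1)h_{j+1}$. So the scalar part of $\fa^*M_j$ has squared norm $\frac{2(j+1)}n\|M_j\|_2^2$. By (1) and (2),
\[
\Big(n+1-2j-\frac{2(j+1)}n\Big)\|M_j\|_2^2\le\|(\fa^*M_j)^\circ\|_2^2\le\|\fa M_{j+2}\|_2^2\le(n+2j+3)\|M_{j+2}\|_2^2.
\]
Thus $\|M_j\|_2^2\le(1+O(n^{-1/2}))\|M_{j+2}\|_2^2$ for $j\le\sqrt n$. Iterating, $i\,\E h_i^2=O(j\,\E h_j^2)$ whenever $1\le i\le j\le\sqrt n$ and $i\equiv j\pmod 2$. Divide by $j$, sum over such $j\ge n^{1/4}$, and use $\sum_j\E h_j^2\le1$.
\end{proof}

\begin{lemma}\label{lem:goe}
For every $\alpha>0$ there is $\varepsilon>0$ such that any oracle $f$ on GOE matrices with $|f|\le1$ and $|\Cov(f,h)|\ge\alpha$ yields an $(\varepsilon/4,\Omega(1/\log^2n))$-finder.
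\end{lemma}

\begin{proof}
Write $f^t=T_{e^{-t}}f$ and $h^t=T_{e^{-t}}h$. Let $t_1=n^{-\varepsilon}$ with $\varepsilon<1/8$. Lemma \ref{lem:fock}(3), applied to degrees up to $n^{2\varepsilon}$, shows that $h^{t_1}$ has variance $O(\varepsilon)+o(1)$. So $|\Cov(f^{t_1},h^{t_1})|\le\alpha/4$ for small $\varepsilon$.

The oracle sees only $O(\log n)$ bits of each entry. Hence for a small enough $t_0=1/\poly(n)$, noise of rate $2t_0$ changes its input with probability $o(1)$. Then $\Cov(f^{t_0},h^{t_0})=\Cov(f,h)+o(1)$.

Put $\Phi_t=\sqrt t\,\nabla f^t$ and $\Psi_t=\sqrt t\,\nabla h^t$. By \eqref{eq:grad}, both have Frobenius norm at most $1$ pointwise. The derivative of $\Cov(f^t,h^t)$ is $-\E\tr(\Phi_t\Psi_t)/t$, so
\begin{equation}\label{eq:semigroup}
\int_{t_0}^{t_1}\E|\tr(\Phi_t\Psi_t)|\,\frac{dt}t\ge\frac\alpha2.
\end{equation}

We next show that $H\Psi_t$ is small. By Lemma \ref{lem:fock}(2), the degree-$j$ part of $(B\nabla h^t)^\circ$ is $e^{-tj}(1-e^{-2t})(\fa^*M_{j-1})^\circ$. Therefore
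\[
\|(H\Psi_t)^\circ\|_2^2\le\frac tn\sum_j4t^2e^{-2tj}(n+2j)\,2j\,\E h_j^2=O(t^2+t/n)=O(t_1^2).
\]
Write $H\Psi_t=\lambda I+D$ with $D$ traceless. Multiply on the left by the spectral projection of $H$ for $[-t_1,t_1]$. By (F2), w.o.p.\ $|\lambda|\sqrt{t_1n/2}\le t_1+\|D\|_F$. It follows that $\E\|H\Psi_t\|_F=O(\sqrt{t_1})$.

Let $\Pi$ be the spectral projection of $H$ for $[-n^{-\varepsilon/4},n^{-\varepsilon/4}]$. Then $\E\|(I-\Pi)\Psi_t\|_F=O(n^{-\varepsilon/4})$, and \eqref{eq:semigroup} gives $\int_{t_0}^{t_1}\E\|\Pi\Phi_t\|_F\,dt/t\ge\alpha/3$.

The finder picks $\ln t$ uniformly in $[\ln t_0,\ln t_1]$, estimates $\Phi_t$ by \eqref{eq:grad}, and applies $\col$ to the estimate. By \eqref{eq:col}, its output satisfies $\E\|\Pi v\|^2=\Omega(1/\log^2n)$. Finally, $\omega_{n^{-\varepsilon/4}}(A,v)\ge\|\Pi v\|^2$.
\end{proof}

\subsection{Symmetric sign matrices}

\begin{lemma}\label{lem:sym}
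An oracle that approximates the determinant of a random symmetric sign matrix to relative error $n^{-3}$ with probability at least $0.9$ yields a $(1/8,\Omega(1))$-finder.
\end{lemma}

\begin{proof}
Border $A$ with a random sign vector $x$ and a random corner sign $z$. The determinant becomes $z\Det A-x^T(\adj A)x$. By Markov's inequality, for at least $9\%$ of the matrices $A$ the oracle fails on the bordered matrix with probability at most $0.11$. Fix such an $A$. By (F1)--(F3) we may assume that $A$ is invertible, $\|A\|\le3\sqrt n$ and $\|A^{-1}\|_F^2\ge\sqrt n/2$. The bordered determinant then has absolute value at most $2n\|\adj A\|$.

For $i\ne j$, query the four vectors obtained by flipping any subset of $\{x_i,x_j\}$. The alternating sum of the four determinants is $-8x_ix_j(\adj A)_{ij}$. All four answers are accurate with probability at least $0.56$. So w.o.p.\ the median of $n$ trials gives $(\adj A)_{ij}$ to within $n^{-2}\|\adj A\|$.

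The equation $(A\adj A)_{ki}=0$, for any $k\ne i$, then gives $(\adj A)_{ii}$ to within $n^{-1}\|\adj A\|$. We obtain a matrix $M$ with $\|M-\adj A\|_F\le2n^{-1/2}\|\adj A\|$. Consequently
\[
\|AM\|_F/\|M\|_F=O\big(\sqrt n/\|A^{-1}\|_F+1\big)=O(n^{1/4}).
\]
By \eqref{eq:col}, the unit vector $v=\col(M)$ satisfies $\|Av\|\le n^{3/8}$ with probability $1-o(1)$.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Theorem Statement}

\begin{theorem}[Random determinants are $\BQL$-hard]\label{thm:main}
There is an absolute constant $c>0$ such that, for all constants $\alpha,b>0$, each of the following tasks is $\BQL$-hard. Probabilities are over $A$ and the oracle's coins.
\begin{enumerate}
\item[(a)] In an independent ensemble, output $\sgn\Det A$ with probability at least $1/2+n^{-c}$.
\item[(b)] In an independent ensemble, output $f\in[-1,1]$ with $|\Cov(f,1_{X(A)\le\theta_n})|\ge\alpha$ for some thresholds $\theta_n$.
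\item[(c)] In the GOE, output $f\in[-1,1]$ with $|\Cov(f,\varphi_n(\Det A))|\ge\alpha$ for some Borel functions $\varphi_n:\R\to[-1,1]$.
\item[(d)] In an independent ensemble or the GOE, output $\hat X$ with
\[
\Pr[|\hat X-X(A)|\le b]\ge\Pr[|N(0,1)|\le b]+\alpha.
\]
\item[(e)] For symmetric sign matrices, output $\Det A$ to relative error $n^{-3}$ with probability at least $0.9$.
\end{enumerate}
\end{theorem}

The $\theta_n$ and $\varphi_n$ need not be computable. Taking $b$ small in (d) shows that it is hard to approximate $|\Det A|$ within a factor $e^{o(\sqrt{\log n})}$ on any constant fraction of the inputs. The exponent $\sqrt{\log n}$ is optimal, by the logarithmic law.

\begin{corollary}\label{cor:main}
Let $D(n)\ge\log n$ be nondecreasing. If one of these tasks has fan-in-$2$ circuits of depth $D(n)$, then every problem in $\BQL$ has non-uniform circuits of depth $O(D(\poly(n)))$. If one of them can be performed in space $D(n)$, then every problem in $\BQL$ can be decided in space $O(D(\poly(n)))$ with polynomial advice.

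Conversely, if $\BQL$ has circuits of logarithmic depth, then in all four ensembles so does the task of approximating $\Det A$ to relative error $1/\poly(n)$ with probability $1-1/\poly(n)$.
\end{corollary}

\subsection{Proof of Theorem \ref{thm:main}}

The reduction of Theorem \ref{thm:finder} calls its finder in parallel, and each of our finders calls its oracle in parallel. So their composition is a shallow reduction. Parts (b), (c) and (e) now follow from Lemmas \ref{lem:mag}, \ref{lem:goe} and \ref{lem:sym}. Part (a) follows from Lemma \ref{lem:sign}, provided that $c\le1/100$ and $8c$ is less than the constant of Theorem \ref{thm:finder} for $\varepsilon=1/4$.

For (d), choose $R$ with $\Pr[|N(0,1)|>R-b]<\alpha/4$. Cut $[-R,R]$ into constantly many intervals $I$ of length at most $\alpha/4$, and let $I^+=I+[-b,b]$. If the oracle succeeds, then either $|X|>R-b$, or $\hat X\in I$ and $X\in I^+$ for some $I$. For large $n$, every $I$ satisfies $\Pr[X\in I^+]\le\Pr[|N(0,1)|\le b]+\alpha/4$. Hence
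\[
\sum_I\Cov(1_{\hat X\in I},1_{X\in I^+})\ge\alpha/2.
\]
So for some $I$, the bit $1_{\hat X\in I}$ has covariance bounded away from zero with the threshold at an endpoint of $I^+$. Pick $I$ at random and run the finder of Lemma \ref{lem:mag} or \ref{lem:goe}. Since $\omega\ge0$, this loses only a constant factor. \qed

\subsection{Proof of Corollary \ref{cor:main}}

Substitute the algorithm for the oracle, amplify by majority vote, and fix the random bits. This solves $\Prod$ within the stated bounds, which proves the claim about space.

For depth we must also carry out the logspace reduction to $\Prod$. Each of its output bits is computed by a reversible logspace machine \cite{LMT00}, which we let run a counter after it halts. The bit is then encoded by $(W^T\Lambda W)_{11}$, where $W$ is a polynomial power of the permutation matrix for one step and $\Lambda$ is a diagonal sign matrix. The one-step matrix and $\Lambda$ are computable in $\NC^1$. So each bit is itself an instance of $\Prod$, and two rounds of $\Prod$ suffice. The converse is proved in Appendix \ref{app:quantum}. \qed

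\appendix

\section{The quantum algorithm}\label{app:quantum}

We apply the telescoping product of \cite[Appendix A]{BEM19} to the leading $k\times k$ submatrices $A_k$. By (F3) and a union bound, there is $k_0=\poly\log n$ such that, with probability $1-1/\poly(n)$, we have $\|A_k\|,\|A_k^{-1}\|\le\poly(n)$ for all $k\ge k_0$. Then
\[
\Det A=\Det A_{k_0}\cdot\prod_{k>k_0}\frac1{(A_k^{-1})_{kk}}.
\]
Each factor in the product is the Schur complement of $A_{k-1}$ in $A_k$. So both it and its reciprocal are polynomially bounded in absolute value.

Ta-Shma \cite{Ta13} approximates the entries of the inverse of a polynomially conditioned matrix to inverse polynomial additive error in quantum logspace. This gives each factor, with its sign, to inverse polynomial relative error. The determinant of $A_{k_0}$ needs only depth $\poly(\log\log n)$, and the product can be taken in floating point. For Gaussian entries, a large enough multiple of $\log n$ input bits makes the rounding error negligible.

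Each factor can also be read off from polynomially many parallel threshold queries, which are promise problems in $\BQL$. The product can be formed in logarithmic depth by adding logarithms and counting signs. This proves the converse in Corollary \ref{cor:main}.

\section{Technical Estimates}\label{app:tech}

\begin{lemma}\label{lem:cumulant}
The sum \eqref{eq:KL} differs from $\frac{\rho^4}{12}\sum_e\E_\gamma[y_e^4-6y_e^2P_{ee}+3P_{ee}^2]$ by an amount $\prec n^{-1/4}$.
\end{lemma}

\begin{proof}
We work under the planted law. By \eqref{eq:decomp} and $a\in\cV$,
\[
w'=\rho\sigma^{-2}(u-P\eta),\qquad\text{where}\quad u=-\rho a+g,\quad g=\sigma z-P\xi.
\]
By \eqref{eq:flat}, $u_e\prec n^{-1/2}$ and $|(P\eta)_e|\le P_{ee}^{1/2}\|\eta\|\prec n^{-1/2}$. So the fifth-order remainders in \eqref{eq:Delta} contribute $\prec n^2\cdot n^{-5/2}$ in total.

\emph{Removing $P\eta$.} Deleting $P\eta$ from the cubic and quartic terms changes their sum by at most $\sum_e|(P\eta)_e|\le n\|P\eta\|$ times a factor $\prec n^{-1}$. So it suffices to show that $\E\|P\eta\|^2\prec n^{-1/2}$.

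The $O(|w_e|^3)$ part of $\eta$ has norm $\prec n^{-1/2}$. The rest contributes, up to a factor $\ell^{O(1)}$,
\[
\sum_{e,f}P_{ef}\,\E[G_eG_fa_e^2a_f^2\mid\tau].
\]
The terms with $e=f$ sum to $\prec n^{-1}$. For $e\ne f$, expand $a_e^2a_f^2$ in the variables $G_e,G_f$. Only terms containing both survive, and each has at least two factors that are entries of $P$. So the conditional expectation is $\prec n^{-3}$. Finally, $\sum_{e,f}|P_{ef}|\le N\sqrt{\dim\cV}\prec n^{5/2}$. This proves the bound.

\emph{Moments of one coordinate.} Fix $e$ and condition on $\tau$. Put $p=P_{ee}$, and let $\simeq$ denote equality up to $\prec n^{-5/2}$. Set
\[
\alpha_2=\E a_e^2=y_e^2+p,\qquad \alpha_4=\E a_e^4\simeq y_e^4+6y_e^2p+3p^2.
\]
Given $G$ as well, $g_e$ is a centered sum of independent variables. Its cumulants are
\begin{gather*}
\kappa_2=\sigma^2p+\sum_fP_{ef}^2\psi''(G_f,w_f),\qquad \kappa_2-2\sigma^2p\prec n^{-3/2},\\
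\kappa_3=-\sum_fP_{ef}^3\psi'''(G_f,w_f)\prec n^{-2},\qquad\kappa_4\prec n^{-3}.
\end{gather*}
It follows that
\[
\E u_e^4\simeq\rho^4\alpha_4+12\rho^2\sigma^2p\alpha_2+12\sigma^4p^2,\qquad
\E[a_eu_e^3]\simeq-\rho^3\alpha_4-6\rho\sigma^2p\alpha_2.
\]

Next we use $\E[G_eY]=\E[\partial_eY]$, where $\partial_e$ is the discrete derivative in $G_e$. We have $\partial_ea_e=-p$ and $\partial_ew_f\prec n^{-1}$. Hence $\partial_e\kappa_2\prec n^{-2}$ and $\partial_e\kappa_3\prec n^{-3}$. Taking $Y=a_e^3$, and then $Y=\E[u_e^3\mid G]=-\rho^3a_e^3-3\rho a_e\kappa_2+\kappa_3$, gives
\[
\E[G_ea_e^3]\simeq-3p\alpha_2,\qquad\E[G_eu_e^3]\simeq3\rho p(\rho^2\alpha_2+2\sigma^2p).
\]
Given $G$, the variable $u_e+p\xi_e$ is independent of $\xi_e$, whose variance is $\sigma^2+O(|w_e|)$. So
\[
\E[\xi_eu_e^3]\simeq-3\sigma^2p(\rho^2\alpha_2+2\sigma^2p).
\]
Also $\eta_eu_e^3\simeq0$. Combining these through \eqref{eq:decomp}, and using $\rho^2=1-\sigma^2$, we get
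\begin{align*}
I_3&:=\E[B_eu_e^3-G_ea_e^3]\simeq-(1-\sigma^2)^2\alpha_4+(6-15\sigma^2+12\sigma^4)p\alpha_2+6\sigma^2(1-2\sigma^2)p^2,\\
I_4&:=\sigma^{-2}\E[u_e^4-a_e^4]\simeq-(2-\sigma^2)\alpha_4+12(1-\sigma^2)p\alpha_2+12\sigma^2p^2.
\end{align*}
By \eqref{eq:Delta}, coordinate $e$ contributes
\[
\frac{\rho^4}{12\sigma^4}\big(-4I_3+(2-3\sigma^2)I_4\big)\simeq\frac{\rho^4}{12}(\alpha_4-12p\alpha_2+12p^2)\simeq\frac{\rho^4}{12}(y_e^4-6y_e^2p+3p^2).
\]
Summing over the $N\le n^2$ coordinates completes the proof.
\end{proof}

The next two lemmas adapt arguments of \cite{NV14,BPZ15}. We include proofs of the forms that we need.

\begin{lemma}\label{lem:deloc}
The bound \eqref{eq:deloc} holds w.o.p.
\end{lemma}

\begin{proof}
Let $M$ consist of the first $n-k$ rows of $A$, let $m_j$ be its columns, and let $\lambda=n^{3/4}$. Then $J_k\preceq\lambda(M^TM+\lambda)^{-1}$. By Sherman--Morrison, the $j$th diagonal entry of the right side is $1/(1+r_j)$, where $r_j=m_j^T(MM^T-m_jm_j^T+\lambda)^{-1}m_j$.

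The inverse in $r_j$ is independent of $m_j$ and has Frobenius norm at most $n^{-1/4}$. Its trace is within $1/\lambda$ of $r=\tr(MM^T+\lambda)^{-1}$. By Hanson--Wright, $|r_j-r|\le1/2$ for all $j$ w.o.p. So every diagonal entry lies in $[2\delta/3,2\delta]$, where $\delta=1/(1+r)$.

The diagonal entries sum to $k+\lambda r\le k+\lambda/\delta$. Hence $2n\delta/3\le k+\lambda/\delta$, which gives $\delta\le\max(3k/n,\sqrt{3\lambda/n})$.
\end{proof}

\begin{lemma}\label{lem:girko}
The bounds \eqref{eq:zeta} hold, and $X-\sum_{k\le n}\zeta_k\to0$ in probability.
\end{lemma}

\begin{proof}
Put $z_k=\sqrt{2L}\,\zeta_k=x_k^TJ_kx_k/k-1$. Hanson--Wright gives $\E|z_k|^q=O(k^{-q/2})$. The conditional variance of $z_k$ is $2/k$ for Gaussians and $2/k-2\sum_j(J_k)_{jj}^2/k^2$ for signs. By \eqref{eq:deloc}, the expected deviations from $2/k$ sum to $O(1)$. This proves \eqref{eq:zeta}.

The base-times-height formula gives $(\Det A)^2=n!\prod_k(1+z_k)$ whenever all factors are positive. Let $k_0=\lceil L^{1/4}\rceil$. For each $k\le k_0$ we have $L^{-2}\le k(1+z_k)\le kL$ with probability $1-O(1/L)$. The upper bound is Markov's inequality. The lower bound is Berry--Esseen, applied to a unit vector in the range of $J_k$, whose entries are $O(n^{-1/16})$ by \eqref{eq:deloc}. So these $k$ contribute $o(\sqrt L)$ in probability to $\sum_k\ln(1+z_k)$. They do the same to $\sum_kz_k$, by the variance bound.

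By the fourth moment bound, with probability $1-o(1)$ all $k>k_0$ satisfy $|z_k|\le1/2$. Then $\ln(1+z_k)=z_k-z_k^2/2+O(|z_k|^3)$. The cubic terms have total mean $O(1)$, and $\sum_k(z_k^2-\E[z_k^2\mid\cF_k])$ has variance $O(1)$. Hence $\sum_k\ln(1+z_k)=\sum_kz_k-L+o(\sqrt L)$ in probability. Since $\ln n!-L=\ln(n-1)!$, the claim follows.
\end{proof}

\section{Booleanization details}\label{app:bool}

Apart from the oracle layer, each reduction has a constant number of stages. A stage performs polynomially many operations of the following kinds in parallel: iterated addition, multiplication of two numbers, comparison, taking a median, sampling a scalar, and evaluating an elementary function of a scalar.

The first four are in logspace-uniform $\NC^1$. Elementary functions of $O(\log n)$-bit numbers are tables of polynomial size that can be generated in logarithmic space. The same is true of the coefficients $d_t$. Gaussians are sampled by the Box--Muller formula. The long numbers in Lemma \ref{lem:sym} are handled exactly, and $M$ is then rescaled by a power of two and rounded.

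The only other operations are the matrix square roots needed to sample from $\gamma$. A uniform frame is $Z(Z^TZ)^{-1/2}$ for a Gaussian matrix $Z$ with $n$ rows and $O(\ell^4)$ columns. Each $\hat R_t$ is $(Z^TZ)^{1/2}$ for a fresh Gaussian matrix with $n-O(\ell^4)$ rows and $\ell$ columns. In both cases $\|Z^TZ/n-I\|\le n^{-1/4}$ w.o.p. So a constant number of terms of the binomial series gives error $n^{-C}$, for any fixed $C$.

Couple the Boolean execution with the one in real arithmetic. W.o.p.\ all numbers other than the long ones above are polynomially bounded. Before applying $\col$ we round to an inverse polynomial grid, which is within the estimation error allowed in the lemmas, so all nonzero denominators are at least $1/\poly(n)$. Each continuous stage therefore magnifies errors by at most $\poly(n)$.

The discontinuous steps in sampling are the rounding of Gaussian queries and the tossing of biased coins. Each compares a threshold with a variable of polynomially bounded density. With a large enough multiple of $\log n$ bits, all these comparisons agree in the two executions except with an arbitrarily small inverse polynomial probability. The quantities $\E\omega$ and $\E\bar S$ then change by arbitrarily small inverse polynomials, which all our estimates allow.

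\end{document}
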